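\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\Rm}{\mathsf{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Sharp inequalities on symmetric spaces]{A sharp isoperimetric inequality and sharp fractional Poincar\'e-Sobolev inequalities on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an irreducible symmetric space of noncompact type, of dimension $n$ and of any rank, which is not a real hyperbolic space of dimension at least three. We prove that every set $E\subset X$ of finite volume satisfies
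\[
P(E)^{2}\geq n^{2}\omega_{n}^{2/n}|E|^{2-2/n}+4|\rho|^{2}|E|^{2},
\]
where $|\rho|^{2}$ is the bottom of the spectrum (Theorem \ref{th1.2}). Both constants are optimal, and the inequality is false on the excluded spaces. It gives a P\'olya-Szeg\H{o} principle from $X$ to $\R^{n}$ that retains the whole spectral gap (Theorem \ref{th1.3}). We deduce that for every real order $0<\gamma<\frac n2$ the sharp constant in the Poincar\'e-Sobolev inequality on $X$ is the best $\gamma$-th order Sobolev constant of $\R^{n}$ (Theorem \ref{th1.4}). The proof uses the cascade of orthogonal roots to present $X$ as a tower of Riemannian submersions with minimal fibers, and a transport argument to absorb the real hyperbolic spaces that occur in the tower.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Hy^{n}$, $n\geq3$, be the real hyperbolic space of curvature $-1$. Written in hyperbolic terms, the Hardy-Sobolev-Maz'ya inequality of the half space is the Poincar\'e-Sobolev inequality
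\begin{equation}\label{1.1}
\int_{\Hy^{n}}|\nabla u|^{2}dV-\frac{(n-1)^{2}}{4}\int_{\Hy^{n}}u^{2}dV\geq C\|u\|_{\frac{2n}{n-2}}^{2},\qquad u\in C_{0}^{\infty}(\Hy^{n}).
\end{equation}
The constant $C$ cannot exceed $S_{n,1}$, where
\[
S_{n,\gamma}=2^{2\gamma}\pi^{\gamma}\frac{\Gamma(\frac n2+\gamma)}{\Gamma(\frac n2-\gamma)}\left(\frac{\Gamma(\frac n2)}{\Gamma(n)}\right)^{2\gamma/n}
\]
is the best Sobolev constant of order $\gamma$ in $\R^{n}$ (see \cite{lieb}). Benguria, Frank and Loss \cite{bfl} discovered that for $n=3$ the whole spectral gap can be subtracted at no cost, that is, $C=S_{3,1}$. For $n\geq4$ the best $C$ is smaller than $S_{n,1}$ (see \cite{tt}). Lu and Yang found the same phenomenon in every dimension for orders close to $\frac n2$:

\begin{theorem}[\cite{ly1}]\label{th1.1}
Let $n\geq3$ and $\frac{n-1}{2}\leq\gamma<\frac n2$. Let $\widetilde P_{\gamma}$ be the operator on $\Hy^{n}$ conformal to the fractional Laplacian on the half space. Then
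\[
\int_{\Hy^{n}}u\widetilde P_{\gamma}u\,dV-\frac{\Gamma(\gamma+\frac12)^{2}}{\pi}\int_{\Hy^{n}}u^{2}dV\geq S_{n,\gamma}\|u\|_{\frac{2n}{n-2\gamma}}^{2},\qquad u\in C_{0}^{\infty}(\Hy^{n}).
\]
\end{theorem}

Poincar\'e-Sobolev inequalities are also known on the other symmetric spaces of noncompact type. They are due to Lu and Yang \cite{ly2} and Flynn, Lu and Yang \cite{fly} in rank one, and to Bhowmik and Pusti \cite{bp} in arbitrary rank. These works do not determine the best constants. The proof of Theorem \ref{th1.1} rests on the conformal flatness of $\Hy^{n}$, which the other irreducible spaces lack.

The purpose of this paper is to find these constants for all orders. It turns out that the phenomenon of Benguria, Frank and Loss is the rule, and that the real hyperbolic spaces are the exception. The reason is an isoperimetric inequality.

Let $X$ be a symmetric space of noncompact type and of dimension $n$, with any invariant metric. We denote by $\rho$ the half sum of the positive restricted roots, counted with multiplicity. Then $2|\rho|$ is the volume entropy of $X$, and $|\rho|^{2}$ is the bottom of the spectrum of $-\Delta$. We write $|E|$ for volume, $P(E)$ for perimeter and $\omega_{n}$ for the volume of the unit ball of $\R^{n}$. Our standing assumption is
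\begin{equation}\label{A}
\text{no irreducible factor of $X$ is a real hyperbolic space of dimension $\geq3$.}\tag{A}
\end{equation}
It holds for every irreducible space of rank at least two, and for the complex, quaternionic and octonionic hyperbolic spaces. Our main result is the following.

\begin{theorem}\label{th1.2}
Assume (\ref{A}). Then every measurable set $E\subset X$ of finite volume satisfies
\begin{equation}\label{1.2}
P(E)^{2}\geq n^{2}\omega_{n}^{2/n}|E|^{2-\frac2n}+4|\rho|^{2}|E|^{2}.
\end{equation}
Neither constant can be increased. On $\Hy^{n}$ with $n\geq3$, inequality (\ref{1.2}) fails for small balls.
\end{theorem}

On $\Hy^{2}$ this is the classical inequality $P(E)^{2}\geq4\pi|E|+|E|^{2}$. Equality holds for all geodesic balls of a complex hyperbolic space.

Let $u^{*}$ be the radial nonincreasing function on $\R^{n}$ that is equimeasurable with $|u|$. Theorem \ref{th1.2} has the following functional form.

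\begin{theorem}\label{th1.3}
Assume (\ref{A}). Let $1\leq s<\infty$ and $\bar s=\max\{s,2\}$. Then for $u\in C_{0}^{\infty}(X)$,
\begin{equation}\label{1.3}
\|\nabla u\|_{L^{s}(X)}^{\bar s}-\Big(\frac{2|\rho|}{s}\Big)^{\bar s}\|u\|_{L^{s}(X)}^{\bar s}\geq\|\nabla u^{*}\|_{L^{s}(\R^{n})}^{\bar s},
\end{equation}
and $2|\rho|/s$ cannot be replaced by a larger number. In particular,
\begin{equation}\label{1.4}
\int_{X}|\nabla u|^{2}dV-|\rho|^{2}\int_{X}u^{2}dV\geq\int_{\R^{n}}|\nabla u^{*}|^{2}dx.
\end{equation}
\end{theorem}

Thus the Euclidean Sobolev, Gagliardo-Nirenberg, Nash and logarithmic Sobolev inequalities hold on $X$ with their Euclidean constants after the full Poincar\'e term is subtracted. Another consequence is the Faber-Krahn inequality
\[
\lambda_{1}(\Omega)\geq|\rho|^{2}+\lambda_{1}(\Omega^{*}),
\]
where $\Omega^{*}$ is the Euclidean ball with the volume of $\Omega$.

Next we turn to fractional and higher orders. Set $L=-\Delta-|\rho|^{2}$ and
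\[
\mathcal A_{\gamma}=L^{\gamma}\quad(0<\gamma\leq1),\qquad \mathcal A_{\gamma}=L(-\Delta)^{\gamma-1}\quad(\gamma\geq1).
\]

\begin{theorem}\label{th1.4}
Assume (\ref{A}) and let $0<\gamma<\frac n2$. Then for $u\in C_{0}^{\infty}(X)$,
\begin{equation}\label{1.5}
\int_{X}u\mathcal A_{\gamma}u\,dV\geq S_{n,\gamma}\left(\int_{X}|u|^{\frac{2n}{n-2\gamma}}dV\right)^{\frac{n-2\gamma}{n}}.
\end{equation}
In particular, for $1\leq\gamma<\frac n2$,
\begin{equation}\label{1.6}
\int_{X}u(-\Delta)^{\gamma}u\,dV-|\rho|^{2\gamma}\int_{X}u^{2}dV\geq S_{n,\gamma}\left(\int_{X}|u|^{\frac{2n}{n-2\gamma}}dV\right)^{\frac{n-2\gamma}{n}}.
\end{equation}
The constants $S_{n,\gamma}$ and $|\rho|^{2\gamma}$ are sharp, and both inequalities are strict unless $u=0$.
\end{theorem}

\begin{remark}
The proofs allow $X$ to be multiplied by a Euclidean factor. By Proposition \ref{p4.4} they also allow a further real hyperbolic factor whose squared entropy is at most half that of the rest. We do not decide exactly which products with a real hyperbolic factor satisfy (\ref{1.2}). Nor do we identify the isoperimetric regions in higher rank.
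\end{remark}

We now describe the closest earlier work. Kalaj \cite{ka} recently proved the Gromov-Ros conjecture, which says that geodesic balls are isoperimetric in rank one. Assuming this for the complex hyperbolic space, Li and Su \cite{ls} had derived first order Sobolev inequalities there. So in rank one Theorem \ref{th1.2} follows from \cite{ka} and a one-variable estimate (Lemma \ref{lm3.2}), and its main new content is in higher rank. There the linear inequality $P(E)\geq2|\rho||E|$ is known (see \cite{ps}). The Euclidean term alone is the subject of the Cartan-Hadamard conjecture, on which see the recent preprints \cite{asnr,cgw}. Comparison with a space form cannot give the second term of (\ref{1.2}) in higher rank, because $X$ contains flat planes.

The step from (\ref{1.2}) to (\ref{1.3}) follows Nguyen \cite{ng1}, who proved the analogue of (\ref{1.3}) on $\Hy^{n}$ for $n\geq4$ and $s\geq\frac{2n}{n-1}$. For further results on $\Hy^{n}$ see \cite{ng2,dgll}.

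Our proof of Theorem \ref{th1.2} has three steps. First, (\ref{1.2}) holds on Damek-Ricci spaces. The variations used for this are those of Kalaj, and we claim no novelty for the method. Second, (\ref{1.2}) passes from the fibers and the base of a Riemannian submersion with minimal fibers to the total space. This remains true when the base is real hyperbolic, although such a base violates (\ref{1.2}), provided the fibers have enough entropy. That is the key estimate of the paper. It combines symmetrization along fibers (see \cite{mhh}) with a transport argument in the spirit of Gromov \cite{gr}. Third, the cascade of orthogonal roots (see \cite{ko,wo}) builds $X$ from such submersions, and the entropy condition always holds. For $SL(3,\mathbb C)/SU(3)$ the resulting minimal foliation appears in \cite{kpp}.

The paper is organized as follows. Section \ref{S2} collects the facts we need on symmetric spaces, Damek-Ricci spaces and rearrangements. Section \ref{S3} treats Damek-Ricci spaces and Section \ref{S4} treats submersions. Theorem \ref{th1.2} is proved in Section \ref{S5}, and Theorems \ref{th1.3} and \ref{th1.4} in Section \ref{S6}.

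\section{Notations and preliminaries}\label{S2}
Functions are real valued. For $v>0$ and $h\geq0$ we put
\[
I_{n,h}(v)=\big(n^{2}\omega_{n}^{2/n}v^{2-2/n}+h^{2}v^{2}\big)^{1/2},\qquad I_{n,h}(0)=0.
\]
We write $M\in\I(n,h)$ if $M$ is a complete $n$-dimensional Riemannian manifold in which $P(E)\geq I_{n,h}(|E|)$ for all sets of finite volume. By approximation it is enough to test bounded open sets with smooth boundary. Multiplying distances by $c$ turns $\I(n,h)$ into $\I(n,h/c)$. We have $\R^{n}\in\I(n,0)$ and $\Hy^{2}\in\I(2,1)$.

\subsection{Symmetric spaces}
We refer to \cite{he}. Let $X=G/K$, let $\vartheta$ be the Cartan involution, and let $\mathcal B$ be the invariant bilinear form on $\mathfrak g$ that induces the metric. Let $\mathfrak a$ be a Cartan subspace, identified with its dual. Let $\Sigma\subset\mathfrak a$ be the restricted root system, with root spaces $\mathfrak g_{\alpha}$ and multiplicities $m_{\alpha}$. Thus $2\rho=\sum_{\alpha\in\Sigma^{+}}m_{\alpha}\alpha$. The multiplicities are invariant under the Weyl group, and $\Sigma$ is irreducible if $X$ is.

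The space $X$ is isometric to the simply connected solvable group with Lie algebra
\[
\mathfrak s=\mathfrak a\oplus\bigoplus_{\alpha\in\Sigma^{+}}\mathfrak g_{\alpha},
\]
equipped with a left invariant metric. The sum is orthogonal, and the scalar product is $\mathcal B$ on $\mathfrak a$ and $-\frac12\mathcal B(\cdot,\vartheta\,\cdot)$ on the root spaces. In particular
\begin{equation}\label{2.1}
[Z,\vartheta Z]=-2|Z|^{2}\alpha,\qquad Z\in\mathfrak g_{\alpha}.
\end{equation}
Balls of radius $r$ have volume $e^{2|\rho|r+o(r)}$ as $r\to\infty$, and $|\rho|^{2}$ is additive under products.

\subsection{Damek-Ricci spaces}\label{S2.2}
Let $\R H\oplus\mathfrak v\oplus\mathfrak z$ be an orthogonal sum, with $|H|=1$, $\dim\mathfrak v=p>0$ and $\dim\mathfrak z=q>0$. Suppose that it is a Lie algebra in which $\ad H$ equals $1$ on $\mathfrak v$ and $2$ on $\mathfrak z$. Then $[\mathfrak v,\mathfrak v]\subset\mathfrak z$, and we define $J_{Z}:\mathfrak v\to\mathfrak v$ by $\langle J_{Z}U,U'\rangle=\langle Z,[U,U']\rangle$. If
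\[
J_{Z}^{2}=-4|Z|^{2}\qquad\text{for all }Z\in\mathfrak z,
\]
then the simply connected group with its left invariant metric is a Damek-Ricci space. Our distances are half those of \cite{btv,dr}. We use the following facts from \cite{dr} and \cite[Chapters 3 and 4]{btv}.
\begin{itemize}
\item The dimension is $n=p+q+1$. The number $p$ is even and $p>q$, so $p\geq4$ if $q\geq2$.
\item The sectional curvature lies in $[-4,0]$.
\item In polar coordinates $(r,\omega)$ about any point, $dV=A(r)\,dr\,d\omega$ with $A(r)=\sinh^{p+q}r\cosh^{q}r$.
\item If $q=1$, the space is complex hyperbolic with holomorphic curvature $-4$.
\end{itemize}

\subsection{Rearrangements}
Let $u^{\star}$ be the nonincreasing rearrangement of $|u|$ on $(0,\infty)$, so that $u^{*}(x)=u^{\star}(\omega_{n}|x|^{n})$. Suppose that $P(E)\geq I(|E|)$ on a manifold $M$ of infinite volume, where $I$ is continuous and positive on $(0,\infty)$. If $u\in C_{0}^{\infty}(M)$, then $u^{\star}$ is locally Lipschitz, and the P\'olya-Szeg\H{o} inequality
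\begin{equation}\label{2.2}
\int_{M}\Phi(|u|,|\nabla u|)\,dV\geq\int_{0}^{\infty}\Phi\big(u^{\star},I(v)|(u^{\star})'|\big)\,dv
\end{equation}
holds. Here $\Phi\geq0$ is any continuous function with $\Phi(0,0)=0$ that is convex and nondecreasing in its second variable. This is the usual consequence of the coarea formula and Jensen's inequality (see \cite{ta}).

We also need Lieb's theorem \cite{lieb}. With $\Delta_{0}$ the Laplacian of $\R^{n}$ and $0<\gamma<\frac n2$, it states that
\begin{equation}\label{2.3}
\langle f,(-\Delta_{0})^{-\gamma}f\rangle\leq S_{n,\gamma}^{-1}\|f\|_{\frac{2n}{n+2\gamma}}^{2}.
\end{equation}
The constant is sharp, and no nonzero extremal has compact support.

\section{The isoperimetric inequality on Damek-Ricci spaces}\label{S3}
In this section $M$ is a Damek-Ricci space and $h=p+2q=n+q-1$. We set $t=\tanh r$ and
\[
V(r)=\int_{0}^{r}A,\qquad\psi=\frac VA,\qquad m=\frac{A'}{A}=p\coth r+2q\coth2r=\frac{n-1}{t}+qt.
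\]
Then $\psi'=1-m\psi$. Let $\Sh$ be the shape operator of the geodesic spheres about a point, and let $\Rm$ be the Jacobi operator in the radial direction. They satisfy $\Sh'+\Sh^{2}+\Rm=0$. The curvature bounds give $\Rm\leq0$ and $\frac1r\leq\Sh\leq2\coth2r$.

\begin{lemma}\label{lm3.1}
For $r>0$ we have
\[
0<\psi'\leq\psi\Sh,\qquad h\psi\geq t,\qquad 3\Sh^{2}-m\Sh+\Rm\leq0.
\]
\end{lemma}
\begin{proof}
Since $m$ decreases, $V=\int_{0}^{r}A'/m<A/m$. Hence $\psi'>0$. Since $rm(r)$ increases, $\psi(r)/r=\int_{0}^{1}A(\tau r)A(r)^{-1}d\tau$ decreases. Hence $\psi'\leq\psi/r\leq\psi\Sh$. The second claim follows by integrating $(At)'=A(n+(q-1)t^{2})\leq hA$.

For the third, note that $m\geq(\frac p2+q)\,2\coth2r$. So $m\geq3\Sh$ unless $(p,q)=(2,1)$, and the claim follows. In the remaining case $M$ is the complex hyperbolic plane and $m=\frac3t+t$. The operators $\Sh$ and $\Rm$ then commute, with pairs of eigenvalues $(\frac1t,-1)$ and $(\frac1t+t,-4)$. The corresponding eigenvalues of $3\Sh^{2}-m\Sh+\Rm$ are $-2$ and $-2(1-t^{2})$.
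\end{proof}

We first check the inequality on balls.

\begin{lemma}\label{lm3.2}
Every geodesic ball $B_{r}$ satisfies $P(B_{r})\geq I_{n,h}(|B_{r}|)$, with equality if $q=1$.
\end{lemma}
\begin{proof}
The claim is that $Q=(A^{2}-h^{2}V^{2})(nV)^{\frac2n-2}\geq1$. If $q=1$, then $nV=\sinh^{n}r$ and $Q=1$. In general $Q(0+)=1$, and $Q'$ has the sign of
\[
\chi=nm\psi-(n-1)-y^{2},\qquad y=h\psi .
\]
So it suffices to prove $\chi\geq0$. We claim that
\begin{equation}\label{3.1}
m'+\frac{m^{2}}{n-1}=n-1+3q-\frac{pq}{n-1}t^{2}\geq\frac{h^{2}}{n^{2}}\Big(n+2-\frac{n-2}{n-1}t^{2}\Big).
\end{equation}
The identity is a direct computation. The two sides of the inequality are affine in $t^{2}$, and both equal $h^{2}/(n-1)$ at $t=1$. At $t=0$, their difference multiplied by $n^{2}$ is
\[
(q-1)\big(n^{2}-4n-(n+2)(q-1)\big).
\]
This is nonnegative, because $q-1=n-p-2\leq n-6$ when $q\geq2$. This proves (\ref{3.1}).

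Since $nm\psi=\chi+n-1+y^{2}$ and $n\psi'=1-y^{2}-\chi$, we have
\[
n\psi\chi'=n^{2}\psi^{2}m'+(\chi+n-1-y^{2})(1-y^{2}-\chi).
\]
Substituting (\ref{3.1}), expanding, and using $y\geq t$, we obtain
\[
n\psi\chi'+b\chi\geq\frac{n-2}{n-1}y^{2}(y^{2}-t^{2})\geq0,\qquad b=n+\frac{2y^{2}+n\chi}{n-1}.
\]
Hence $\chi(r)\exp\int_{1}^{r}b/(n\psi)$ is nondecreasing. It tends to $0$ as $r\to0$, since $\chi(0+)=0$ and $b>0$ near $0$. Therefore $\chi\geq0$.
\end{proof}

The next proof adapts the second variation argument of Kalaj \cite{ka} for rank one symmetric spaces. We give it in full.

\begin{proposition}\label{p3.3}
A Damek-Ricci space belongs to $\I(n,p+2q)$.
\end{proposition}
\begin{proof}
In a homogeneous manifold, sets of least perimeter exist for every volume and are bounded (see \cite[Chapter 4]{ri}). Let $E$ be such a set. Choose a point $o$ minimizing $\int_{E}d(o,x)\,dV(x)$, and take polar coordinates about $o$. The components $\omega_{1},\dots,\omega_{n}$ of $\omega$ then satisfy
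\begin{equation}\label{3.2}
\int_{E}\omega_{i}\,dV=0 .
\end{equation}
Differentiating the identity $\Delta_{x}d(o,x)=m(d(o,x))$ with respect to $o$ gives $\Delta\omega_{i}=m'\omega_{i}$. Together with $\sum\omega_{i}^{2}=1$, this yields
\begin{equation}\label{3.3}
\sum_{i}\omega_{i}\,d\omega_{i}=0,\qquad\sum_{i}|d\omega_{i}|^{2}=-m'.
\end{equation}

\emph{Step 1: the variations.} Define $R=R(r,\sigma)$ by $V(R)=e^{\sigma}V(r)$. Then $\partial_{\sigma}R=\psi(R)$ and $\partial_{r}R=\psi(R)/\psi(r)$. For a smooth function $\varphi$ on the unit sphere, the map
\[
\Psi_{\varphi}(r,\omega)=(R(r,\varphi(\omega)),\omega)
\]
is a locally bi-Lipschitz homeomorphism of $M$. It is smooth off $o$, with Jacobian $e^{\varphi}$.

Write the unit conormal of the reduced boundary $\partial^{*}E$ as $a\,dr+\xi$, where $\xi$ is a covector on the unit sphere. Let $|\xi|_{R}$ be its norm for the metric of the geodesic sphere of radius $R$. The area formula gives
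\[
P(\Psi_{\varphi}E)=\int_{\partial^{*}E}N\big(\varphi,\,a\psi(r)\,d\varphi\big),\qquad
N(\sigma,\eta)=e^{\sigma}\Big(\frac{a^{2}\psi(r)^{2}}{\psi(R)^{2}}+|\xi-\eta|_{R}^{2}\Big)^{1/2}.
\]
We take
\[
\varphi=\varepsilon\omega_{i}+c_{i}(\varepsilon),\qquad c_{i}(\varepsilon)=-\log\Big(|E|^{-1}\int_{E}e^{\varepsilon\omega_{i}}dV\Big).
\]
These maps preserve the volume of $E$. By (\ref{3.2}), $c_{i}'(0)=0$ and $\sum c_{i}''(0)=-1$. The integrand and its $\varepsilon$-derivatives are uniformly bounded on bounded sets, also near $o$, so we may differentiate under the integral sign.

Sum the second derivatives at $\varepsilon=0$ over $i$. The sum is nonnegative by minimality. The mixed terms cancel by (\ref{3.3}), and the Hessian of $N$ in $\eta$ at $(0,0)$ is at most $|\eta|_{r}^{2}$. Therefore
\begin{equation}\label{3.4}
0\leq\int_{\partial^{*}E}\big(N_{\sigma\sigma}-N_{\sigma}-a^{2}\psi^{2}m'\big),
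\end{equation}
where the derivatives are taken at $(0,0)$.

\emph{Step 2: the sign of the integrand.} Let $Y$ be the vector dual to $\xi$, so that $a^{2}+|Y|^{2}=1$. The Riccati equation gives
\[
\partial_{r}|\xi|_{r}^{2}=-2\langle\Sh Y,Y\rangle,\qquad\partial_{r}^{2}|\xi|_{r}^{2}=\langle(6\Sh^{2}+2\Rm)Y,Y\rangle.
\]
Write $N(\sigma,0)=e^{\sigma}F(\sigma)^{1/2}$ and $z=a^{2}\psi'+\psi\langle\Sh Y,Y\rangle$. Then $F(0)=1$, $F'(0)=-2z$, and
\[
\tfrac12F''(0)=a^{2}(2\psi'^{2}-\psi\psi'')+\langle(3\psi^{2}\Sh^{2}+\psi^{2}\Rm-\psi\psi'\Sh)Y,Y\rangle .
\]
Moreover $N_{\sigma\sigma}-N_{\sigma}=\frac12F''(0)-z-z^{2}$. From $\psi'=1-m\psi$ we get
\[
2\psi'^{2}-\psi\psi''-\psi'=\psi'^{2}+m'\psi^{2},\qquad1+\psi'=m\psi+2\psi'.
\]
So the integrand of (\ref{3.4}) equals
\[
(a^{2}\psi'^{2}-z^{2})+\psi^{2}\langle(3\Sh^{2}-m\Sh+\Rm)Y,Y\rangle-2\psi\psi'\langle\Sh Y,Y\rangle .
\]
By Lemma \ref{lm3.1} we have $z\geq\psi'>0$, so the first two terms are nonpositive. The third is negative unless $Y=0$. Hence $Y=0$ almost everywhere on $\partial^{*}E$.

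It follows that the indicator of $E$ depends only on $r$, up to a null set. Let $r_{1}$ be the essential supremum of $r$ on $E$. The sphere of radius $r_{1}$ then lies in $\partial^{*}E$, and Lemma \ref{lm3.2} gives
\[
P(E)\geq P(B_{r_{1}})\geq I_{n,h}(|B_{r_{1}}|)\geq I_{n,h}(|E|).\qedhere
\]
\end{proof}

\section{Riemannian submersions with minimal fibers}\label{S4}
Throughout this section $B$ is a Lie group with a left invariant metric, and $\pi:M\to B$ is a Riemannian submersion from a complete manifold. We assume that all fibers belong to $\I(n_{1},h_{1})$, with $n_{1}\geq2$. We also assume that they are minimal. Equivalently, the horizontal lift $\widetilde Z$ of each vector field $Z$ on $B$ satisfies
\begin{equation}\label{4.1}
\dv\widetilde Z=(\dv Z)\circ\pi .
\end{equation}
Let $n=\dim M$. For $0\leq w\in C_{0}^{\infty}(B)$ we define
\[
\mathcal P(w)=\int_{B}\sqrt{|\nabla w|^{2}+I_{n_{1},h_{1}}(w)^{2}}\,dV .
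\]

\begin{lemma}\label{lm4.1}
If $\mathcal P(w)\geq I_{n,h}(\int_{B}w\,dV)$ for all such $w$, then $M\in\I(n,h)$.
\end{lemma}
\begin{proof}
Let $E\subset M$ be bounded and open, with smooth boundary and outer normal $\nu$. Let $w(b)$ be the volume of $E\cap\pi^{-1}(b)$, and put $f=I_{n_{1},h_{1}}(w)$. These functions are bounded and have compact support, and $\int_{B}w=|E|$.

Let $Z$ and $\varphi\geq0$ be smooth on $B$, with $|Z|^{2}+\varphi^{2}\leq1$. The Jacobian of $\pi|_{\partial E}$ is the length of the vertical part $\nu^{\mathrm v}$ of $\nu$. We apply the divergence theorem with (\ref{4.1}), the coarea formula, and the inequality in the fibers. This gives
\[
P(E)\geq\int_{\partial E}\big(\langle\widetilde Z,\nu\rangle+\varphi|\nu^{\mathrm v}|\big)\geq\int_{B}\big(w\dv Z+\varphi f\big)dV .
\]
Left translations are isometries, so this inequality also holds for every left translate of the pair $(w,f)$. Average the translates against a smooth approximate identity, and call the result $(w_{\varepsilon},f_{\varepsilon})$. Taking the supremum over $Z$ and $\varphi$, we get
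\[
P(E)\geq\int_{B}\sqrt{|\nabla w_{\varepsilon}|^{2}+f_{\varepsilon}^{2}}\,dV\geq\mathcal P(w_{\varepsilon})-\|f_{\varepsilon}-I_{n_{1},h_{1}}(w_{\varepsilon})\|_{1}.
\]
Both $f_{\varepsilon}$ and $I_{n_{1},h_{1}}(w_{\varepsilon})$ tend to $f$ in $L^{1}$, and $\int_{B}w_{\varepsilon}=|E|$. The lemma follows.
\end{proof}

To handle a real hyperbolic base we need two elementary lemmas.

\begin{lemma}\label{lm4.2}
Let $F(x)=\varepsilon^{2}-x^{2}-Cx^{-\kappa}$ with $C,\kappa>0$. Suppose that $F$ vanishes at $0<x_{-}<x_{+}$. Then
\[
F(x)\geq\tfrac32(x_{+}-x)(x-x_{-}),\qquad x_{-}\leq x\leq x_{+}.
\]
\end{lemma}
\begin{proof}
Put $g(x)=\kappa Cx^{-\kappa-1}$, so that $F'=g-2x$. The mean of $g$ over $[x_{-},x_{+}]$ is $x_{+}+x_{-}$. On this interval $g(x)\geq x_{+}g(x_{+})/x$, and the mean of $1/x$ is at least $2/(x_{+}+x_{-})$. Hence
\[
g(x_{+})\leq\frac{(x_{+}+x_{-})^{2}}{2x_{+}}\leq\frac{x_{+}+3x_{-}}{2}.
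\]
So $G(x)=F(x)-\frac32(x_{+}-x)(x-x_{-})$ satisfies $G(x_{\pm})=0$ and $G'(x_{+})\leq0$. Also $G'$ is convex. If $G$ were negative somewhere in the interval, then $G'$ would be negative at one point, positive at a later point, and nonpositive at $x_{+}$. This is impossible for a convex function.
\end{proof}

Let $d\geq1$, $h_{1},h_{2}>0$, $h^{2}=h_{1}^{2}+h_{2}^{2}$ and $0\leq\phi<\frac\pi2$. For $0\leq T\leq1$, let $\mu(T)$ be the maximum of $a_{1}^{n_{1}}a_{2}^{d}$ over all $a_{1},a_{2}\geq0$ and $b_{1},b_{2}\in\R$ such that
\begin{equation}\label{4.2}
a_{1}^{2}+b_{1}^{2}\leq1-T^{2},\qquad a_{2}^{2}+b_{2}^{2}\leq T^{2},\qquad h_{1}b_{1}+h_{2}b_{2}=h\sin\phi .
\end{equation}
We put $\mu(T)=0$ if there are no such numbers. The constraints define a convex set of points $(T,a,b)$, so $\mu^{1/(n_{1}+d)}$ is concave on the interval where they can be met. Hence $\{\mu>0\}$ is an interval, and $\mu$ is continuous in its interior.

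\begin{lemma}\label{lm4.3}
If $h_{1}^{2}\geq2h_{2}^{2}$ and $\varepsilon=\cos\phi$, then
\[
\int_{0}^{1}\mu(T)\,dT\geq\int_{0}^{\varepsilon}(\varepsilon^{2}-x^{2})^{n_{1}/2}x^{d}\,dx .
\]
\end{lemma}
\begin{proof}
We compare level sets. Let $\lambda>0$ be less than the maximum of the integrand on the right. That integrand is at least $\lambda$ exactly where
\[
F(x)=\varepsilon^{2}-x^{2}-\lambda^{2/n_{1}}x^{-2d/n_{1}}\geq0 .
\]
Since $F$ is strictly concave, this set is an interval $[x_{-},x_{+}]$ with $x_{-}>0$ and $F(x_{\pm})=0$.

For $(x,y)$ in the disc $y^{2}\leq(x_{+}-x)(x-x_{-})$, we set
\[
a_{2}=x,\qquad b_{2}=\frac{h_{2}}{h}\sin\phi+y,\qquad b_{1}=\frac{h_{1}}{h}\sin\phi-\frac{h_{2}}{h_{1}}y,\qquad T=\sqrt{a_{2}^{2}+b_{2}^{2}}.
\]
Then $h_{1}b_{1}+h_{2}b_{2}=h\sin\phi$. Since $h^{2}/h_{1}^{2}\leq\frac32$, Lemma \ref{lm4.2} gives
\[
1-T^{2}-b_{1}^{2}=\varepsilon^{2}-x^{2}-\frac{h^{2}}{h_{1}^{2}}y^{2}\geq\varepsilon^{2}-x^{2}-F(x)=\lambda^{2/n_{1}}x^{-2d/n_{1}}.
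\]
Thus $T<1$. Taking $a_{1}^{2}=1-T^{2}-b_{1}^{2}$ shows that $\mu(T)\geq\lambda$.

The point $(a_{2},b_{2})$ runs over a disc of diameter $x_{+}-x_{-}$ that does not contain the origin. Its norm $T$ therefore covers an interval of length $x_{+}-x_{-}$. So $|\{\mu\geq\lambda\}|\geq x_{+}-x_{-}$, and we integrate in $\lambda$.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{p4.4}
Let $k=\dim B$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $B\in\I(k,h_{2})$;
\item[(b)] $B$ is real hyperbolic of curvature $-c^{2}$, and $h_{2}=(k-1)c$ satisfies $h_{1}^{2}\geq2h_{2}^{2}$.
\end{enumerate}
Then $M\in\I(n,h)$, where $h^{2}=h_{1}^{2}+h_{2}^{2}$.
\end{proposition}
\begin{proof}
We verify the hypothesis of Lemma \ref{lm4.1}. Let $W=\int_{B}w\,dV>0$.

\medskip
Case (a). By (\ref{2.2}) and Minkowski's inequality,
\[
\mathcal P(w)^{2}\geq\mathcal P_{0}^{2}+\Big(h_{2}\int_{0}^{\infty}v|(w^{\star})'|\,dv\Big)^{2}+\Big(h_{1}\int_{0}^{\infty}w^{\star}dv\Big)^{2}=\mathcal P_{0}^{2}+h^{2}W^{2},
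\]
where
\[
\mathcal P_{0}=\int_{0}^{\infty}\sqrt{I_{k,0}(v)^{2}|(w^{\star})'|^{2}+I_{n_{1},0}(w^{\star})^{2}}\,dv .
\]
The number $\mathcal P_{0}$ is the Euclidean perimeter of the set
\[
\{(x,y)\in\R^{n_{1}}\times\R^{k}:\ \omega_{n_{1}}|x|^{n_{1}}<w^{\star}(\omega_{k}|y|^{k})\},
\]
which has volume $W$. Hence $\mathcal P_{0}\geq I_{n,0}(W)$, as required.

\medskip
Case (b). Balls are isoperimetric in $B$. By (\ref{2.2}) we may therefore assume that $w=w(r)$ is radial, nonincreasing and Lipschitz. Let $[0,r_{1})$ be the set where it is positive. Put $d=k-1$ and $R=c^{-1}\sinh cr$. The sphere of radius $r$ has area $k\omega_{k}R^{d}$ and mean curvature $\sqrt{h_{2}^{2}+(d/R)^{2}}$.

Fix $\phi\in[0,\frac\pi2)$, take $\mu$ as above, and let $\bar\mu=\int_{0}^{1}\mu$. We define $T(r)$ for $0<r<r_{1}$ by
\[
\frac1{\bar\mu}\int_{0}^{T(r)}\mu=\frac{k\omega_{k}}{W}\int_{0}^{r}wR^{d}\,dr .
\]
Then $T$ is increasing and of class $C^{1}$, and
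\begin{equation}\label{4.3}
\mu(T)T'=\frac{k\omega_{k}\bar\mu}{W}\,wR^{d}.
\end{equation}
The integrand of $\mathcal P(w)$ is at least $-Tw'+\sqrt{1-T^{2}}\,I_{n_{1},h_{1}}(w)$. We integrate by parts. The boundary terms vanish since $R(0)=w(r_{1})=0$, and we get $\mathcal P(w)\geq\int_{B}w\Lambda\,dV$, where
\[
\Lambda=T'+T\sqrt{h_{2}^{2}+(d/R)^{2}}+\sqrt{1-T^{2}}\sqrt{h_{1}^{2}+n_{1}^{2}(\omega_{n_{1}}/w)^{2/n_{1}}}.
\]
At each $r$, choose $a_{i},b_{i}$ in (\ref{4.2}) realizing $\mu(T)$. We apply the Cauchy-Schwarz inequality, then the arithmetic-geometric mean inequality with $n=1+d+n_{1}$ terms, and then (\ref{4.3}):
\begin{align*}
\Lambda&\geq h\sin\phi+T'+d\,\frac{a_{2}}{R}+n_{1}a_{1}\Big(\frac{\omega_{n_{1}}}{w}\Big)^{1/n_{1}}\\
&\geq h\sin\phi+n\Big(\frac{\omega_{n_{1}}\mu(T)T'}{wR^{d}}\Big)^{1/n}
=h\sin\phi+n\Big(\frac{k\omega_{k}\omega_{n_{1}}\bar\mu}{W}\Big)^{1/n}.
\end{align*}
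The ball of radius $\varepsilon=\cos\phi$ in $\R^{n_{1}}\times\R^{k}$ has volume
\[
k\omega_{k}\omega_{n_{1}}\int_{0}^{\varepsilon}(\varepsilon^{2}-x^{2})^{n_{1}/2}x^{d}dx .
\]
So Lemma \ref{lm4.3} gives $k\omega_{k}\omega_{n_{1}}\bar\mu\geq\omega_{n}\cos^{n}\phi$. Consequently
\[
\mathcal P(w)\geq hW\sin\phi+I_{n,0}(W)\cos\phi .
\]
The supremum of the right side over $\phi$ is $I_{n,h}(W)$. This completes the proof.
\end{proof}

\section{The cascade of orthogonal roots and the proof of Theorem \ref{th1.2}}\label{S5}
Let $X$ be irreducible, and put $\Sigma_{1}=\Sigma$. Given a nonempty $\Sigma_{j}$, let $\theta_{j}$ be the highest root of one of its irreducible components, with positivity inherited from $\Sigma$. We set
\[
\Gamma_{j}=\{\alpha\in\Sigma_{j}:\langle\alpha,\theta_{j}\rangle>0\},\qquad
\Sigma_{j+1}=\{\alpha\in\Sigma_{j}:\langle\alpha,\theta_{j}\rangle=0\}.
\]
The process stops with $\Sigma_{l+1}=\emptyset$, and the roots $\theta_{1},\dots,\theta_{l}$ are orthogonal.

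A highest root is dominant and has maximal length in its component. Hence $\Sigma^{+}$ is the disjoint union of the $\Gamma_{j}$, and
\begin{equation}\label{5.1}
\langle\alpha,\theta_{j}\rangle=\tfrac12|\theta_{j}|^{2}\qquad\text{for }\alpha\in\Gamma_{j}\setminus\{\theta_{j}\}.
\end{equation}
We define
\[
\mathfrak v_{j}=\bigoplus_{\alpha\in\Gamma_{j}\setminus\{\theta_{j}\}}\mathfrak g_{\alpha},\qquad\mathfrak z_{j}=\mathfrak g_{\theta_{j}},\qquad\mathfrak s_{j}=\R\theta_{j}\oplus\mathfrak v_{j}\oplus\mathfrak z_{j}.
\]
Let $p_{j}=\dim\mathfrak v_{j}$ and $q_{j}=\dim\mathfrak z_{j}$. Let $\mathfrak a_{0}$ be the orthogonal complement of $\theta_{1},\dots,\theta_{l}$ in $\mathfrak a$. Then $\mathfrak s=\mathfrak s_{1}\oplus\dots\oplus\mathfrak s_{l}\oplus\mathfrak a_{0}$ is an orthogonal sum.

By (\ref{5.1}), the map $\alpha\mapsto\theta_{j}-\alpha$ agrees on $\Gamma_{j}\setminus\{\theta_{j}\}$ with minus the reflection in $\theta_{j}$. It is thus an involution of this set that preserves multiplicities. Therefore
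\begin{equation}\label{5.2}
\sum_{\alpha\in\Gamma_{j}}m_{\alpha}\alpha=\Big(\frac{p_{j}}2+q_{j}\Big)\theta_{j}.
\end{equation}
Setting $\eta_{j}=(\frac{p_{j}}2+q_{j})|\theta_{j}|$, we obtain
\begin{equation}\label{5.3}
4|\rho|^{2}=\eta_{1}^{2}+\dots+\eta_{l}^{2}.
\end{equation}

\begin{lemma}\label{lm5.1}
Each $\mathfrak s_{j}$ is a subalgebra. Let $S_{j}$ be the corresponding group, with the induced metric.
\begin{enumerate}
\item If $p_{j}>0$, then $S_{j}$ is a rescaled Damek-Ricci space and $S_{j}\in\I(\dim S_{j},\eta_{j})$.
\item If $p_{j}=0$, then $S_{j}$ is real hyperbolic, of dimension $q_{j}+1$ and curvature $-|\theta_{j}|^{2}$.
\item If $Y\in\mathfrak s_{j}$ with $j>i$, or if $Y\in\mathfrak a_{0}$, then $\ad Y$ preserves $\mathfrak s_{i}$ and has trace zero on it.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum of an element of $\Gamma_{i}$ and an element of $\Gamma_{j}$ with $j\geq i$ lies in $\Gamma_{i}$ whenever it is a root. This shows that $\mathfrak s_{j}$ is a subalgebra. Together with $\Gamma_{j}\perp\theta_{i}$ for $j>i$, it also gives the invariance in (3). Root vectors act nilpotently. An element $Y\in\mathfrak a$ orthogonal to $\theta_{i}$ has trace zero on $\mathfrak s_{i}$ by (\ref{5.2}). This proves (3). Statement (2) is the half space model.

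For (1), rescale the metric so that $|\theta_{j}|=2$, and put $H=\theta_{j}/2$. By (\ref{5.1}), $\ad H$ equals $1$ on $\mathfrak v_{j}$ and $2$ on $\mathfrak z_{j}$. For $Z\in\mathfrak z_{j}$ and $U\in\mathfrak v_{j}$, the invariance of $\mathcal B$ gives $J_{Z}U=[Z,\vartheta U]$. Since $[Z,U]=0$, the Jacobi identity and (\ref{2.1}) give
\[
J_{Z}^{2}U=[Z,[\vartheta Z,U]]=[[Z,\vartheta Z],U]=-2|Z|^{2}[\theta_{j},U]=-4|Z|^{2}U .
\]
So $S_{j}$ is a Damek-Ricci space, and $\eta_{j}=p_{j}+2q_{j}$ in this normalization. Proposition \ref{p3.3} finishes the proof.
\end{proof}

The next lemma supplies the entropy condition of Proposition \ref{p4.4}(b).

\begin{lemma}\label{lm5.2}
If $X$ is not real hyperbolic, then $p_{1}>0$. Moreover $\eta_{1}^{2}\geq2\eta_{j}^{2}$ whenever $p_{j}=0$.
\end{lemma}
\begin{proof}
If $p_{1}=0$, then all roots other than $\pm\theta_{1}$ are orthogonal to $\theta_{1}$. By irreducibility $\Sigma=\{\pm\theta_{1}\}$, so $X$ is real hyperbolic. This proves the first claim.

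Now let $p_{j}=0$, so that $\eta_{j}=q_{j}|\theta_{j}|$. We distinguish two cases.

Case 1: $|\theta_{j}|=|\theta_{1}|$. The two roots are conjugate under the Weyl group, so $q_{j}=q_{1}$. Since $p_{1}>q_{1}$ by Section \ref{S2.2}, we get $\eta_{1}\geq\frac32\eta_{j}$.

Case 2: $|\theta_{j}|<|\theta_{1}|$. Then $|\theta_{1}|^{2}\geq2|\theta_{j}|^{2}$. The Weyl orbit of $\theta_{j}$ is symmetric and spans $\mathfrak a$. It therefore contains a root $\beta$ with $\langle\beta,\theta_{1}\rangle>0$, and $\beta\in\Gamma_{1}\setminus\{\theta_{1}\}$. Since $\theta_{j}$ is a highest root, $2\theta_{j}$ is not a root. So $2\beta$ is not a root either, and $\beta\neq\theta_{1}-\beta$. Both of these roots lie in $\Gamma_{1}\setminus\{\theta_{1}\}$ and have multiplicity $q_{j}$. Hence $p_{1}\geq2q_{j}$, and $\eta_{1}\geq q_{j}|\theta_{1}|\geq\sqrt2\,\eta_{j}$.
\end{proof}

\textbf{Proof of Theorem \ref{th1.2}}.
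Suppose first that $X$ is irreducible. The case of the hyperbolic plane is classical, so we assume that $X$ is not real hyperbolic. Let $M_{j}$ be the subgroup with Lie algebra $\mathfrak s_{1}\oplus\dots\oplus\mathfrak s_{j}$, with the induced metric. We show by induction that
\begin{equation}\label{5.4}
M_{j}\in\I\Big(\dim M_{j},\sqrt{\eta_{1}^{2}+\dots+\eta_{j}^{2}}\Big).
\end{equation}
For $j=1$ this follows from Lemmas \ref{lm5.1} and \ref{lm5.2}.

For $j\geq2$, Lemma \ref{lm5.1}(3) gives $M_{j}=M_{j-1}\rtimes S_{j}$. The projection onto $S_{j}$ is a Riemannian submersion, because the decomposition of the Lie algebra is orthogonal. Its fibers are left cosets of $M_{j-1}$, so they are isometric to $M_{j-1}$.

A left invariant field $Y$ has divergence $-\tr\ad Y$. For $Y\in\mathfrak s_{j}$ this trace is the same in $S_{j}$ and in $M_{j}$, by Lemma \ref{lm5.1}(3). So (\ref{4.1}) holds for a left invariant frame on $S_{j}$, and hence for all vector fields.

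If $p_{j}>0$, we obtain (\ref{5.4}) from Proposition \ref{p4.4}(a). If $p_{j}=0$, we obtain it from Proposition \ref{p4.4}(b), whose hypothesis holds by Lemma \ref{lm5.2}.

If $\mathfrak a_{0}\neq0$, we apply Proposition \ref{p4.4}(a) once more, to the projection of $X=M_{l}\rtimes\exp\mathfrak a_{0}$ onto the Euclidean space $\exp\mathfrak a_{0}$. By (\ref{5.3}) we conclude that $X\in\I(n,2|\rho|)$. The reducible case follows by applying Proposition \ref{p4.4}(a) to products. This proves (\ref{1.2}).

Small balls show that the first constant is optimal. If the second could be increased, the volume of balls would grow at an exponential rate larger than $2|\rho|$, which is false.

Finally, on $\Hy^{n}$ a Taylor expansion gives
\[
P(B_{r})^{2}-I_{n,0}(|B_{r}|)^{2}=\Big(\frac{n^{2}(n-1)}{n+2}+o(1)\Big)|B_{r}|^{2},\qquad r\to0.
\]
For $n\geq3$ we have $\frac{n^{2}(n-1)}{n+2}<(n-1)^{2}=4|\rho|^{2}$, so (\ref{1.2}) fails. This completes the proof of Theorem \ref{th1.2}. \qed

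\section{Proofs of Theorems \ref{th1.3} and \ref{th1.4}}\label{S6}

\textbf{Proof of Theorem \ref{th1.3}}.
Put $h=2|\rho|$, $f=I_{n,0}(v)|(u^{\star})'|$ and $g=hv|(u^{\star})'|$. By Theorem \ref{th1.2} and (\ref{2.2}),
\[
\|\nabla u\|_{s}\geq\big\|\sqrt{f^{2}+g^{2}}\big\|_{L^{s}(0,\infty)}.
\]
We claim that $\|\sqrt{f^{2}+g^{2}}\|_{s}^{\bar s}\geq\|f\|_{s}^{\bar s}+\|g\|_{s}^{\bar s}$. For $s\geq2$ this follows from $(f^{2}+g^{2})^{s/2}\geq f^{s}+g^{s}$. For $s\leq2$ it is the reverse Minkowski inequality in $L^{s/2}$.

Now $\|f\|_{s}=\|\nabla u^{*}\|_{s}$. Moreover, an integration by parts and H\"older's inequality give
\[
\int_{0}^{\infty}(u^{\star})^{s}dv=s\int_{0}^{\infty}(u^{\star})^{s-1}v|(u^{\star})'|\,dv\leq\frac sh\|u\|_{s}^{s-1}\|g\|_{s}.
\]
So $\|g\|_{s}\geq\frac hs\|u\|_{s}$, and (\ref{1.3}) follows.

For $\varepsilon>0$, the function $u=e^{-(h+\varepsilon)d(o,\cdot)/s}$ belongs to $W^{1,s}(X)$ and satisfies $|\nabla u|=\frac{h+\varepsilon}{s}u$. Hence $h/s$ cannot be increased. \qed

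\medskip

For orders $\gamma>1$ we also need a comparison of heat flows. It is the classical argument of Talenti \cite{ta} and of Alvino, Lions and Trombetti \cite{alt}, and it uses only the first term of (\ref{1.2}).

\begin{lemma}\label{lm6.1}
Assume (\ref{A}). For nonnegative $f,g\in L^{2}(X)$ and $\tau>0$,
\[
\langle e^{\tau\Delta}f,g\rangle\leq\langle e^{\tau\Delta_{0}}f^{*},g^{*}\rangle .
\]
\end{lemma}
\begin{proof}
For a radial nonincreasing $F\geq0$ in $L^{2}(\R^{n})$, write $f\prec F$ if $\int_{0}^{v}f^{\star}\leq\int_{0}^{v}F^{\star}$ for all $v$. This relation implies $\langle f,g\rangle\leq\langle F,g^{*}\rangle$, by the Hardy-Littlewood inequality.

Let $f\prec F$ and $\lambda>0$. Put $u=(\lambda-\Delta)^{-1}f$ and $U=(\lambda-\Delta_{0})^{-1}F$. Then $U$ is radial and nonincreasing. Integrating the equation for $u$ over its level sets and using the isoperimetric inequality gives Talenti's estimate
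\[
-I_{n,0}(v)^{2}(u^{\star})'(v)\leq\int_{0}^{v}(f^{\star}-\lambda u^{\star})\qquad\text{for a.e. }v,
\]
where $u^{\star}$ is locally absolutely continuous. For $U$ and $F$ the same relation holds with equality. So $z(v)=\int_{0}^{v}(u^{\star}-U^{\star})$ satisfies
\[
I_{n,0}^{2}z''\geq\lambda z,\qquad z(0)=0,\qquad z'(\infty)=0 .
\]
If $z$ were positive somewhere, there would be a point with $z>0$ and $z'>0$. From that point on $z$ would be convex and increasing, contradicting $z'(\infty)=0$. Hence $u\prec U$.

We start from $F=f^{*}$ and iterate. Since $e^{\tau\Delta}=\lim_{k\to\infty}(1-\frac\tau k\Delta)^{-k}$ strongly, and likewise for $\Delta_{0}$, the lemma follows.
\end{proof}

\textbf{Proof of Theorem \ref{th1.4}}.
Let $f$ be bounded with compact support. We claim that
\begin{equation}\label{6.1}
\langle f,\mathcal A_{\gamma}^{-1}f\rangle\leq\langle f^{*},(-\Delta_{0})^{-\gamma}f^{*}\rangle,
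\end{equation}
where the left side is defined by the spectral theorem. The suprema below are over $\varphi\in C_{0}^{\infty}(X)$.

Case 1: $0<\gamma\leq1$. For $\lambda>0$, (\ref{1.4}) and the Hardy-Littlewood inequality give
\begin{align*}
\langle f,(L+\lambda)^{-1}f\rangle&=\sup\big(2\langle f,\varphi\rangle-\langle\varphi,(L+\lambda)\varphi\rangle\big)\\
&\leq\sup\big(2\langle f^{*},\varphi^{*}\rangle-\|\nabla\varphi^{*}\|_{2}^{2}-\lambda\|\varphi^{*}\|_{2}^{2}\big)\\
&\leq\langle f^{*},(\lambda-\Delta_{0})^{-1}f^{*}\rangle .
\end{align*}
For $\gamma=1$ we let $\lambda\to0$. For $\gamma<1$ we integrate against $\frac{\sin\pi\gamma}{\pi}\lambda^{-\gamma}d\lambda$. In both cases we obtain (\ref{6.1}).

Case 2: $1<\gamma<\frac n2$. Let $\delta=\frac{\gamma-1}{2}$ and $g=(-\Delta)^{-\delta}f\in L^{2}(X)$. Let $D^{2}$ denote the right side of (\ref{6.1}). By Lemma \ref{lm6.1} and Plancherel's formula,
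\[
\langle g,\varphi\rangle\leq\frac1{\Gamma(\delta)}\int_{0}^{\infty}\tau^{\delta-1}\langle e^{\tau\Delta}|f|,|\varphi|\rangle\,d\tau\leq\langle(-\Delta_{0})^{-\delta}f^{*},\varphi^{*}\rangle\leq D\|\nabla\varphi^{*}\|_{2}.
\]
Using (\ref{1.4}) again, we get
\[
\langle f,\mathcal A_{\gamma}^{-1}f\rangle=\langle g,L^{-1}g\rangle=\sup\big(2\langle g,\varphi\rangle-\langle\varphi,L\varphi\rangle\big)\leq D^{2}.
\]
This proves (\ref{6.1}).

Now let $s=\frac{2n}{n-2\gamma}$ and $0\neq u\in C_{0}^{\infty}(X)$, and take $f=|u|^{s-2}u$. The function $f^{*}$ has compact support, so (\ref{2.3}) is strict for it. With (\ref{6.1}) and the Cauchy-Schwarz inequality we obtain
\[
\|u\|_{s}^{2s}=\langle u,f\rangle^{2}\leq\langle u,\mathcal A_{\gamma}u\rangle\langle f,\mathcal A_{\gamma}^{-1}f\rangle<S_{n,\gamma}^{-1}\langle u,\mathcal A_{\gamma}u\rangle\|u\|_{s}^{2s-2}.
\]
This is (\ref{1.5}) with strict inequality. Inequality (\ref{1.6}) follows from the spectral theorem, since $x^{\gamma}-a^{\gamma}\geq(x-a)x^{\gamma-1}$ for $x\geq a>0$ and $\gamma\geq1$.

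It remains to prove sharpness. Since $X$ is complete, $C_{0}^{\infty}(X)$ is a core for every positive power of $-\Delta$ (see \cite{ch}). So $|\rho|^{2\gamma}$, the bottom of the spectrum of $(-\Delta)^{\gamma}$, cannot be increased.

If (\ref{1.5}) or (\ref{1.6}) holds with a constant $C$ in place of $S_{n,\gamma}$, then $\langle u,(-\Delta)^{\gamma}u\rangle\geq C\|u\|_{s}^{2}$. By duality,
\[
\langle f,(-\Delta)^{-\gamma}f\rangle\leq C^{-1}\|f\|_{\frac{2n}{n+2\gamma}}^{2},\qquad f\in C_{0}^{\infty}(X).
\]
We apply this to $f(\exp_{o}x)=F(x/\varepsilon)$, where $0\leq F\in C_{0}^{\infty}(\R^{n})$, and divide by $\varepsilon^{n+2\gamma}$. The heat kernel $p_{\tau}$ of $X$ satisfies
\[
\varepsilon^{n}p_{\varepsilon^{2}\tau}(\exp_{o}\varepsilon x,\exp_{o}\varepsilon y)\longrightarrow(4\pi\tau)^{-n/2}e^{-|x-y|^{2}/4\tau}\qquad(\varepsilon\to0).
\]
We write $(-\Delta)^{-\gamma}=\Gamma(\gamma)^{-1}\int_{0}^{\infty}\tau^{\gamma-1}e^{\tau\Delta}d\tau$ and use Fatou's lemma. This gives (\ref{2.3}) for $F$, with $C$ in place of $S_{n,\gamma}$. Hence $C\leq S_{n,\gamma}$, and the proof of Theorem \ref{th1.4} is complete. \qed

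\end{document}
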